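\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\GG}{\Gamma\backslash G}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corol}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{conjecture}{Conjecture}

\title[Equidistribution of complex zeros]{Equidistribution of complex zeros on hyperbolic manifolds}
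\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed hyperbolic manifold of any dimension, we prove that the complex zeros of Laplace eigenfunctions equidistribute, with no exceptional subsequence. As a consequence, eigenfunctions are never exponentially small on a set of positive measure, and their order of vanishing is $o(\lambda)$. The underlying result is that every sequence of eigenfunctions has full analytic microsupport.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected hyperbolic manifold of dimension $n=d+1\geq 2$, with Laplacian $\Delta\geq 0$. An \emph{eigenfunction of frequency} $\lambda\geq 1$ is a solution of
\[
\Delta u=\Big(\frac{d^2}{4}+\lambda^2\Big)u,\qquad \|u\|_{L^2(M)}=1 .
\]
The \emph{Grauert tube} $M_\C:=\{w\in TM\,|\,|w|<\pi/2\}$ carries a complex structure for which $t+i\tau\mapsto\tau\dot\gamma(t)$ is holomorphic for each unit speed geodesic $\gamma$, see \cite{GS,LS}. Every eigenfunction has a holomorphic extension $u^\C$ to $M_\C$ \cite{KS}, whose zeros define the current
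\[
[Z_u]=\frac{i}{\pi}\pl\bar\pl\log|u^\C| .
\]
Zelditch \cite{Ze} proved that on an analytic manifold with ergodic geodesic flow, $\lambda^{-1}[Z_u]$ converges to $\frac i\pi\pl\bar\pl|w|$ along a subsequence of density one of any eigenbasis. This leaves open the \emph{full sequence problem}: in negative curvature, can an exceptional subsequence exist? The quantum unique ergodicity conjecture of Rudnick--Sarnak \cite{RS} predicts that it cannot, and it would be enough to know that all semiclassical measures have full support. To our knowledge, the problem has been solved only in the cases where such information is available:
\begin{itemize}
\item hyperbolic surfaces, by Dyatlov--Jin \cite{DJ}, and negatively curved surfaces, by Dyatlov--Jin--Nonnenmacher \cite{DJN};
\item hyperbolic manifolds without compact immersed totally geodesic submanifolds of dimension $2\leq m<n$, by Kim--Miller \cite{KM};
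\item Hecke eigenfunctions on certain arithmetic manifolds, see \cite{Li,SS}.
\end{itemize}

On a general hyperbolic manifold, Kim and Miller show that the support of a semiclassical measure contains the cosphere bundle of some compact totally geodesic submanifold. They use Cohen's extension \cite{Co} of the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}. This principle requires porosity along all lines, which fails near such submanifolds. These are present in most of the standard examples, for instance in all arithmetic manifolds of simplest type with $n\geq3$. The entropy bounds of \cite{An,AN} do not exclude concentration on a totally geodesic hypersurface either.

We solve the full sequence problem for all closed hyperbolic manifolds:

\begin{theorem}\label{Th1}
Let $M$ be a closed connected hyperbolic manifold (of any dimension), and let $u_k$ be any sequence of eigenfunctions with frequencies $\lambda_k\to\infty$. Then
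\[
\frac{1}{\lambda_k}\log|u_k^\C(w)|\longrightarrow|w|\quad\text{in }L^1_{\rm loc}(M_\C),
\qquad\text{and thus}\qquad
\frac1{\lambda_k}[Z_{u_k}]\longrightarrow\frac i\pi\pl\bar\pl|w|
\]
as currents.
\end{theorem}

The function $e^{-\lambda|w|}u^\C(w)$ is an FBI transform of $u$. The next statement therefore says that the analytic microsupport of any sequence of eigenfunctions is the whole cosphere bundle. Theorem \ref{Th1} will be deduced from it.

\begin{theorem}\label{Th2}
Let $M$ be as in Theorem \ref{Th1}, let $\mc U\subset M_\C$ be open and non-empty, and let $\eps>0$. There is $c>0$ such that every eigenfunction satisfies
\[
\sup_{w\in\mc U}e^{-\lambda|w|}|u^\C(w)|\geq c\,e^{-\eps\lambda}.
\]
\end{theorem}

There are consequences on the real manifold, proved in Appendix \ref{app:real}. Below, $|\mathbb S^d|$ and $|\mathbb B^d|$ are the volumes of the unit sphere of $\R^{d+1}$ and of the unit ball of $\R^d$.

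\begin{corol}\label{cor:real}
In the setting of Theorem \ref{Th1}:
\begin{enumerate}
\item $\|u_k\|_{L^2(E)}\geq e^{-o(\lambda_k)}$ for every measurable set $E\subset M$ of positive measure;
\item the largest order of vanishing of $u_k$ is $o(\lambda_k)$;
\item if the $u_k$ are real, then for every non-negative $\psi\in C^\infty(M)$,
\[
\limsup_{k\to\infty}\frac1{\lambda_k}\int_{\{u_k=0\}}\psi\,d\mc H^{d}\leq\frac{|\mathbb S^d|}{2\pi|\mathbb B^d|}\int_M\psi .
\]
\end{enumerate}
\end{corol}

The general estimates of Donnelly--Fefferman \cite{DF} are $e^{-C\lambda}$ in (1) (for open $E$), $C\lambda$ in (2), and a constant depending on $M$ in (3). In negative curvature, Hezari \cite{He} improved the bound on the order of vanishing along a subsequence of density one.

Hyperbolicity of the dynamics alone does not imply Theorem \ref{Th2}: some quantized hyperbolic automorphisms of higher dimensional tori have eigenfunctions carried by a proper subtorus \cite{Ke}. We also point out what is not proved here. We obtain no rate in (1), and in particular we do not show that semiclassical measures have full support. Constant curvature is used in an essential way, and the following remains open in dimension at least three:

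\begin{conjecture}
Theorem \ref{Th1} holds, in a small tube, on every closed real analytic manifold of negative curvature.
\end{conjecture}

\textbf{Method of proof}: We adapt the main idea of the work of Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ} on scattering rigidity. There, an analytic radial estimate shows that the expansion of a hyperbolic flow turns weak information near a source or a sink into exponential decay of an FBI transform, however irregular the trapped set may be. Analytic continuation then makes a local statement global. Their estimate concerns a fixed solution of a transport equation and does not apply to a sequence of eigenfunctions, so we prove a semiclassical counterpart by hand.

Our trapped set is the microsupport $K$ of the sequence, a closed set invariant by the geodesic flow. Suppose that an unstable horocycle of direction $\nu$, based at a limit point of some orbit, is not contained in $K$. The flow reproduces this gap at arbitrarily small scales along the orbit. This gives analytic regularity in the codirection $\nu$ on the stable horosphere, and by analytic continuation the trace of $K$ on this horosphere cannot have $\nu$ as a normal (Proposition \ref{prop:radial}). The continuation step is the classical proof of the microlocal Holmgren theorem of Kashiwara and H\"ormander, see \cite[\S 8]{Sj} and \cite[Theorem 8.5.6]{Ho}.

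The use of horocycles to produce gaps goes back to \cite{DJ}, and that of Ratner's theorem in this context to \cite{ADM,KM}. What is new is that our estimate treats one direction at a time. It can thus be applied \emph{on} a totally geodesic submanifold contained in $K$, in the directions transverse to it, and it shows that $K$ contains a larger one.\\

\textbf{Notations}: In Sections \ref{sec:prelim}--\ref{sec:radial} and Appendix \ref{app:FBI}, a sequence $(u_k,\lambda_k)$ with $\lambda_k\to\infty$ is fixed and the index $k$ is omitted. A quantity is \emph{exponentially small} if it is $\mc O(e^{-c\lambda})$ along this sequence for some $c>0$. We set $s=d/2+i\lambda$.

\section{Boundary distributions and the microsupport}\label{sec:prelim}

\subsection{Geometric preliminaries}

Passing to a double cover, we assume that $M$ is orientable. Write $M=\Gamma\backslash\HH^n$ with $\Gamma\subset G:={\rm Isom}^+(\HH^n)$. We use the upper half-space model, with base point $o=(0,1)$ and boundary $\R^d\cup\{\infty\}$. Let $\jmath(y)=y/|y|^2$, and define elements of $G$ by their action on the boundary:
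\[
a_t(y)=e^ty,\qquad n_x(y)=y+x,\qquad \bar n_\xi=\jmath\circ n_{-\xi/2}\circ\jmath\qquad(t\in\R,\ x,\xi\in\R^d).
\]
A frame $g\in G$ determines the oriented geodesic $t\mapsto ga_to$ from $g0$ to $g\infty$. Let $v_g$ be its velocity at $t=0$. We keep the notation $g$ for the class in $\GG$. Note that
\begin{equation}\label{eq:contraction}
n_xa_t=a_tn_{e^{-t}x}.
\end{equation}
A \emph{horocycle} through $g$, of direction $\nu\neq0$, is a set $gU$ where $U=\{n_{t\nu}\}_{t\in\R}$ or $U=\{\bar n_{t\nu}\}_{t\in\R}$. The group $gUg^{-1}$ has one fixed point at infinity, which is respectively $g\infty$ or $g0$.

We call a closed set $K\subset\GG$ \emph{invariant} if it is stable under right multiplication by the $a_t$ and by the rotations $\SO(d)$. Whether $g\in K$ then depends only on the oriented geodesic of $g$, so we may speak of the geodesics contained in $K$. Let $\mc P$ be the set of totally geodesic subspaces $P\subset\HH^n$ of dimension at least $2$ whose stabilizer $\Gamma_P$ in $\Gamma$ acts cocompactly on $P$. It includes $\HH^n$. It is countable, because $\pl P$ is the limit set of the finitely generated group $\Gamma_P$. We say that $K$ \emph{contains} $P$ if it contains all oriented geodesics of $P$.

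The next lemma is a form of results of Ratner \cite{Ra} and Shah \cite{Sh}.

\begin{lemma}\label{lem:ratner}
If a closed invariant set $K$ contains a horocycle $gU$, then it contains some $P\in\mc P$ which is preserved by $gUg^{-1}$. The fixed point of $gUg^{-1}$ lies in $\pl P$.
\end{lemma}

\begin{proof}
By Ratner's orbit closure theorem \cite{Ra}, the closure of $\Gamma gU$ is $\Gamma Lg$, where $L\supset gUg^{-1}$ is a closed connected subgroup in which $\Gamma\cap L$ is cocompact. Being non-compact, $L$ fixes no point of $\HH^n$. It fixes no point at infinity either. Otherwise $\Gamma\cap L$ would be infinite cyclic and would preserve a geodesic. Each orbit of $L$ in $\HH^n$ would then stay within bounded distance of this geodesic, which is false for the orbits of $gUg^{-1}$.

A connected subgroup of $G$ without fixed point in $\overline{\HH^n}$ preserves a totally geodesic subspace $P$ with $\dim P\geq2$, and acts on it as the full group ${\rm Isom}^+(P)$, see \cite[\S4.4]{CG}. Since $\Gamma\cap L$ is cocompact in $L$, we have $P\in\mc P$. The orbits of $gUg^{-1}$ in $P$ converge to its fixed point $q$, so $q\in\pl P$.

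The set $K$ contains the images under $L$ of the geodesic of $g$, which has $q$ as one endpoint. Take an element of $L$ which translates along a geodesic of $P$ and has $q$ as repelling point. Its powers make the geodesic of $g$ converge to a geodesic of $P$, which thus lies in $K$. Finally $L$ is transitive on the oriented geodesics of $P$.
\end{proof}

\begin{lemma}\label{lem:generic}
For each $P\in\mc P$ there is $g\in G$ with $g0,g\infty\in\pl P$ such that:
\begin{enumerate}
\item $ga_{t_j}\to g$ in $\GG$ for some sequence $t_j\to+\infty$;
\item if $P'\in\mc P$ and $\pl P'$ contains $g0$ or $g\infty$, then $P\subset P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $\Gamma_P$, the frames with $g0,g\infty\in\pl P$ form a principal $\SO(d)$-bundle over the unit tangent bundle of $\Gamma_P\backslash P$. The flow $a_t$ preserves the lift of the Liouville measure, so (1) holds almost everywhere by Poincar\'e recurrence. If $P\not\subset P'$, then $\pl P\cap\pl P'$ has measure zero in $\pl P$. As $\mc P$ is countable, (2) also holds almost everywhere.
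\end{proof}

\subsection{Boundary distributions}

The spherical principal series is the irreducible unitary representation of $G$ on $L^2(\R^d)$ given by
\[
\pi(b)f(y)=|(b^{-1})'(y)|^{s}f(b^{-1}y),\qquad b\in G,
\]
where $|(b^{-1})'|$ is the conformal factor. The unit vector $f_0=c_d(1+|y|^2)^{-s}$ is fixed by the stabilizer of $o$. View $u$ as a unit vector of $L^2(\GG)$. The vectors $u$ and $f_0$ have the same matrix coefficient, namely the spherical function of parameter $\lambda$. Hence there is an isometric $G$-equivariant map $\iota:L^2(\R^d)\to L^2(\GG)$ with $\iota f_0=u$.

The smooth vectors of $\pi$ are the $f$ such that $f$ and $\check f(y):=|y|^{-2s}f(\jmath y)$ are smooth on $\R^d$. They include the Schwartz functions. Let $\|f\|_N$ be the sum of the $C^N$ norms of $f$ and $\check f$ on $\{|y|\leq2\}$. For a smooth vector $f$ and $g\in\GG$, we set
\[
\jap{T_g,f}:=(\iota f)(g).
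\]
The Lie algebra acts on $f$ and $\check f$ by first order operators with coefficients $\mc O(\lambda)$. By equivariance and the Sobolev inequality on the compact manifold $\GG$, there are $C,N$ depending only on $M$ such that
\begin{equation}\label{eq:T}
\jap{T_{gb},f}=\jap{T_g,\pi(b)f},\qquad |\jap{T_g,f}|\leq C\lambda^N\|f\|_N .
\end{equation}

In particular $u(ga_to)=c_de^{-ts}\jap{T_g,(1+e^{-2t}|y|^2)^{-s}}$. Both sides extend holomorphically to $|\Im t|<\pi/2$, and for $0\leq\tau<\pi/2$ we obtain
\begin{equation}\label{eq:poisson}
|u^\C(\tau v_g)|=c_d\,e^{\lambda\tau}|\jap{T_g,p_\tau}|,\qquad p_\tau(y):=(1+e^{-2i\tau}|y|^2)^{-s}.
\end{equation}
We have $\check p_\tau=(|y|^2+e^{-2i\tau})^{-s}$. The arguments of $1+e^{-2i\tau}|y|^2$ and $|y|^2+e^{-2i\tau}$ lie in $[-2\tau,0]$, and $|z^{-i\lambda}|=e^{\lambda\arg z}$. Therefore $\|p_\tau\|_N=\mc O(\lambda^N)$, and
\begin{equation}\label{eq:upper}
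|u^\C(w)|\leq C\lambda^{2N}e^{\lambda|w|}\quad\text{on compact subsets of }M_\C .
\end{equation}

\subsection{The microsupport}

For $\mu>0$ and $x,\xi\in\R^d$, let
\[
\phi^\mu_{x,\xi}(y):=e^{-i\lambda\xi\cdot y-\lambda\mu|y-x|^2/2},\qquad W^\mu_g(x,\xi):=\jap{T_g,\phi^\mu_{x,\xi}} .
\]
We drop the superscript when $\mu=1$. By \eqref{eq:T}, $W_g$ is bounded by a polynomial in $\lambda,|x|,|\xi|$, uniformly in $g$, and the flow acts by scaling:
\begin{equation}\label{eq:scaling}
W^\mu_{ga_t}(x,\xi)=e^{-ts}\,W_g^{\mu e^{-2t}}(e^tx,e^{-t}\xi).
\end{equation}
The FBI inversion formula gives, for a Schwartz function $f$,
\begin{equation}\label{eq:inversion}
\jap{T_g,f}=2^{-d}(\lambda/\pi)^{3d/2}\int_{\R^{2d}}(f,\phi_{x,\xi})_{L^2}\,W_g(x,\xi)\,dx\,d\xi .
\end{equation}

\begin{definition}
The microsupport $\MS_g\subset\R^{2d}$ is the complement of the set of points near which $W_g$ is uniformly exponentially small. We put
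\[
K:=\{g\in\GG\,|\,(0,0)\in\MS_g\}.
\]
\end{definition}

The following properties are proved in Appendix \ref{app:FBI}.

\begin{lemma}\label{lem:MS}
\begin{enumerate}
\item If $(x,\xi)\notin\MS_g$, then $W_{g'}(x',\xi')$ is exponentially small, uniformly for $(g',x',\xi')$ near $(g,x,\xi)$.
\item The set $K$ is closed and invariant, and $(x,\xi)\in\MS_g$ if and only if $gn_x\bar n_\xi\in K$.
\item The set $K$ is not empty.
\item If $e^{-\lambda|w|}u^\C(w)$ is uniformly exponentially small on a non-empty open subset of $M_\C$, then $K\neq\GG$.
\end{enumerate}
\end{lemma}

For $g\in\GG$, the trace of $K$ on the stable horosphere of $g$ is the closed set
\[
X_g:=\{x\in\R^d\,|\,gn_x\in K\}.
\]
A unit vector $\nu$ is an \emph{exterior normal} to a closed set $X\subset\R^d$ if there are $x_0\in X$ and $R>0$ such that the open ball $B(x_0+R\nu,R)$ does not meet $X$. We can now state our radial estimate. It is the analytic core of the paper, and Section \ref{sec:radial} is devoted to it.

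\begin{proposition}\label{prop:radial}
Let $\nu$ be an exterior normal to $X_g$, and assume that $ga_{t_j}\to g_\infty$ in $\GG$ for some sequence $t_j\to+\infty$. Then $g_\infty\bar n_{\sigma\nu}\in K$ for all $\sigma\in\R$.
\end{proposition}

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}

We begin with an elementary lemma, a special case of an argument of Bony \cite{Bo}.

\begin{lemma}\label{lem:bony}
Let $X\subset\R^d$ be a closed set containing $0$. If all exterior normals to $X$ lie in a linear subspace $V$, then $V^\perp\subset X$.
\end{lemma}

\begin{proof}
Let $e\in V^\perp$ be a unit vector and $f(t):=\dist(te,X)^2$. If $x$ is a point of $X$ nearest to $te$, then $te-x$ is zero or a multiple of an exterior normal, so it is orthogonal to $e$. Thus $f(t')\leq|t'e-x|^2=f(t)+(t'-t)^2$ for all $t,t'$. It follows that $f'=0$, and $f=f(0)=0$.
\end{proof}

\begin{proposition}\label{prop:full}
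One has $K=\GG$.
\end{proposition}

\begin{proof}
We first check that $K$ contains a horocycle. Take $g\in K$, so that $0\in X_g$. If $X_g=\R^d$ we are done. Otherwise $X_g$ has an exterior normal, and Proposition \ref{prop:radial} applies to any limit point of $ga_t$ as $t\to+\infty$.

By Lemma \ref{lem:ratner}, $K$ contains some $P\in\mc P$. Choose one of maximal dimension, and let $g$ be a frame given by Lemma \ref{lem:generic}. Then $g\in K$, and $g^{-1}\pl P=V\cup\{\infty\}$ for a linear subspace $V\subset\R^d$ of dimension $\dim P-1$.

We claim that every horocycle $gU$ contained in $K$ has its direction in $V$. Indeed, Lemma \ref{lem:ratner} provides $P'\in\mc P$, contained in $K$ and preserved by $gUg^{-1}$, whose boundary contains $g0$ or $g\infty$. By the choice of $g$ we have $P\subset P'$, and by maximality $P'=P$. So $U$ preserves $V\cup\{\infty\}$. This set is also preserved by $\jmath$, and the claim follows for both types of horocycles.

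Now apply Proposition \ref{prop:radial} with $g_\infty=g$. By the claim, all exterior normals to $X_g$ lie in $V$, and Lemma \ref{lem:bony} gives $V^\perp\subset X_g$. In other words $K$ contains the horocycle $\{gn_{t\nu}\}$ for every non-zero $\nu\in V^\perp$. By the claim again, $V^\perp=\{0\}$. Hence $P=\HH^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
If the statement fails, there are eigenfunctions $u_k$ such that $e^{-\lambda_k|w|}|u_k^\C|\leq k^{-1}e^{-\eps\lambda_k}$ on $\mc U$. No subsequence of $\lambda_k$ is bounded, for otherwise a limit of the $u_k$ would be an eigenfunction whose extension vanishes on $\mc U$. So $\lambda_k\to\infty$, and Lemma \ref{lem:MS}(4) contradicts Proposition \ref{prop:full}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
We argue as in \cite{Ze}. The functions $\Phi_k:=\lambda_k^{-1}\log|u_k^\C|$ are plurisubharmonic, and $\Phi_k\leq|w|+o(1)$ locally uniformly by \eqref{eq:upper}. By Theorem \ref{Th2}, no subsequence tends to $-\infty$ locally uniformly. So every subsequence has a further subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi\leq|w|$, see \cite[Theorem 4.1.9]{Ho}. Suppose that $\Phi<|w|$ at some point. By upper semicontinuity and Hartogs' lemma (same reference), there is $c>0$ such that $\Phi_k\leq|w|-c$ near this point for all large $k$ in the subsequence. This contradicts Theorem \ref{Th2}. Hence $\Phi=|w|$, and the convergence of the currents follows by applying $\frac i\pi\pl\bar\pl$.
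\end{proof}

\section{A radial estimate for the microsupport}\label{sec:radial}

This section contains the proof of Proposition \ref{prop:radial}. In \S\ref{ssec:width} we compare Gaussians of different widths. In \S\ref{ssec:decay} we use the flow to make one FBI transform feel two gaps of $K$ at once, and in \S\ref{ssec:end} we conclude by the maximum principle.

\subsection{Changing the width of the Gaussians}\label{ssec:width}

\begin{lemma}\label{lem:width}
Let $\mc V\subset\R^{2d}$ be a bounded measurable set on which $W_g=\mc O(e^{-c\lambda})$, and fix $\mu>0$. For $(x,\xi)$ in a compact set,
\[
|W^\mu_g(x,\xi)|\leq C\lambda^C\big(e^{-c\lambda}+e^{-\lambda q}\big),\qquad q:=\inf_{(x',\xi')\notin\mc V}\frac{\mu|x-x'|^2+|\xi-\xi'|^2}{2(1+\mu)} .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the quadratic expression under the infimum. A Gaussian integral gives
\[
|(\phi^\mu_{x,\xi},\phi_{x',\xi'})_{L^2}|=\Big(\frac{2\pi}{\lambda(1+\mu)}\Big)^{d/2}e^{-\lambda Q}.
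\]
Insert this in \eqref{eq:inversion}. On $\mc V$ we use the assumption. Outside $\mc V$ we use $e^{-\lambda Q}\leq e^{-(\lambda-1)q}e^{-Q}$ and the polynomial bound on $W_g$.
\end{proof}

\subsection{Decay along the flow}\label{ssec:decay}

Let $x_0$ and $R$ be as in the definition of the exterior normal $\nu$. By \eqref{eq:contraction}, replacing $g$ by $gn_{x_0}$ does not change $g_\infty$, so we may assume that $x_0=0$. Then $g\in K$, hence $g_\infty\in K$. With $B:=B(R\nu,R)$, Lemma \ref{lem:MS}(2) gives
\begin{equation}\label{eq:gap1}
(B\times\{0\})\cap\MS_g=\emptyset .
\end{equation}
Assume, for contradiction, that $g_\infty\bar n_{\sigma_0\nu}\notin K$ for some real $\sigma_0$, necessarily non-zero. By Lemma \ref{lem:MS}(1) and (2), there are $r\in(0,R]$ and $c_0>0$, \emph{independent of $j$}, such that for all large $j$
\begin{equation}\label{eq:gap2}
W_{ga_{t_j}}=\mc O(e^{-c_0\lambda})\quad\text{on }\{|x|\leq r,\ |\xi-\sigma_0\nu|\leq r\}.
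\end{equation}

Put $\eps=\eps_j:=e^{-t_j}$ and consider the entire function
\[
F_j(\zeta):=\big\langle T_g,e^{-i\lambda\eps\zeta\cdot y-\lambda\eps|y|^2/2}\big\rangle,\qquad\zeta=\xi+ix\in\C^d .
\]
Completing the square and using \eqref{eq:scaling}, we can read it at both ends of the orbit segment:
\begin{equation}\label{eq:twoends}
e^{-\lambda\eps|x|^2/2}|F_j(\xi+ix)|=|W_g^\eps(x,\eps\xi)|=\eps^{-d/2}\big|W^{1/\eps}_{ga_{t_j}}(\eps x,\xi)\big| .
\end{equation}
Define the continuous weight
\[
H(\xi+ix):=\frac{|x|^2}2-\frac12\max\Big(\dist(x,\R^d\setminus B),\ r-|\xi-\sigma_0\nu|\Big)^2 .
\]
It depends neither on $j$ nor on the rates of decay in the two gaps. This is the gain provided by the flow.

\begin{lemma}\label{lem:weight}
Let $\eta>0$ and let $D\subset\C^d$ be compact. For every large enough $j$, one has $\log|F_j|\leq\lambda\eps_j(H+\eta)$ on $D$ as soon as $\lambda$ is large enough (depending on $j$).
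\end{lemma}

\begin{proof}
Let $B'\subset B$ be the concentric closed ball of radius $R-\eta'$, with $\eta'>0$ small. By \eqref{eq:gap1} and compactness, there are $\rho,c_1>0$, independent of $j$, such that $W_g=\mc O(e^{-c_1\lambda})$ on $B'\times\{|\xi|\leq\rho\}$. Apply Lemma \ref{lem:width} to this set, with $\mu=\eps$, at the point $(x,\eps\xi)$. For $j$ large we have $\eps\leq1$ and $|\eps\xi|\leq\rho/2$ on $D$, so that
\[
q\geq\min\Big(\frac{\eps\dist(x,\R^d\setminus B')^2}{2(1+\eps)},\ \frac{\rho^2}{16}\Big).
\]
Next apply Lemma \ref{lem:width} to the frame $ga_{t_j}$ and the set in \eqref{eq:gap2}, with $\mu=1/\eps$, at the point $(\eps x,\xi)$. The quadratic expression is now $\frac{|\eps x-x'|^2+\eps|\xi-\xi'|^2}{2(1+\eps)}$. For $j$ large we have $|\eps x|\leq r/2$ on $D$, so that this time
\[
q\geq\min\Big(\frac{\eps\,(r-|\xi-\sigma_0\nu|)_+^2}{2(1+\eps)},\ \frac{r^2}{16}\Big).
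\]
The constants $c_0,c_1,\rho^2/16,r^2/16$, divided by $\eps$, tend to infinity with $j$. Hence for $j$ large both estimates are governed by the first term of the minimum. We choose first $\eta'$ small, then $j$ large, and finally $\lambda$ large to absorb the factors $C\lambda^C$ and $\eps^{-d/2}$. The result follows from \eqref{eq:twoends}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:radial}}\label{ssec:end}

We look at $H$ on the complex line $z\nu$, $z=\sigma+i\theta$. For $\theta\leq r\leq R$ we have $\dist(\theta\nu,\R^d\setminus B)=\theta_+$, and so
\[
H(z\nu)=\frac{\theta^2}2-\frac12\max\big(\theta_+,\ r-|\sigma-\sigma_0|\big)^2 .
\]
For $0<\delta<r/4$, consider the rectangle containing $0$ and the segment of its boundary
\[
Q_\delta:=\{|\sigma|<|\sigma_0|,\ 0<\theta+\delta<r\},\qquad I_\delta:=\{\sigma=\sigma_0,\ r/4\leq\theta+\delta\leq r/2\}.
\]
Then $H(z\nu)\leq\delta^2/2$ on $\pl Q_\delta$, and $H(z\nu)\leq-3r^2/8$ on $I_\delta$. Let $\omega_\delta$ be the harmonic measure of $Q_\delta$ seen from $0$. Translating by $i\delta$, we see that $\omega_\delta(I_\delta)$ is the value at $i\delta$ of a fixed positive harmonic function on a fixed rectangle, which vanishes on the bottom side. By Hopf's lemma, $\omega_\delta(I_\delta)\geq c_2\delta$ for small $\delta$, with $c_2>0$. We can therefore fix $\delta$ and $\eta>0$ such that
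\[
\int_{\pl Q_\delta}H(z\nu)\,d\omega_\delta(z)\leq\frac{\delta^2}2-\frac38r^2c_2\delta\leq-3\eta .
\]

By continuity, there is $\kappa>0$ such that $H(\zeta+z\nu)\leq H(z\nu)+\eta$ for $|\zeta|\leq\kappa$ and $z\in\pl Q_\delta$. Fix $j$ large enough for Lemma \ref{lem:weight} to hold at all these points. Since $z\mapsto\log|F_j(\zeta+z\nu)|$ is subharmonic, we get for $\lambda$ large
\[
\log|F_j(\zeta)|\leq\lambda\eps\Big(\int_{\pl Q_\delta}H(z\nu)\,d\omega_\delta(z)+2\eta\Big)\leq-\lambda\eps\eta,\qquad|\zeta|\leq\kappa .
\]
By \eqref{eq:twoends}, $W^\eps_g$ is uniformly exponentially small near $(0,0)$. By \eqref{eq:scaling} with $\mu=1$ and $t=t_j/2$, so is $W_{ga_{t_j/2}}$. Thus $ga_{t_j/2}\notin K$, which is impossible since $g\in K$ and $K$ is invariant. \qed

\appendix

\section{Invariance of the microsupport}\label{app:FBI}

We call \emph{wave packet centred at} $(x_0,\xi_0)$ a sequence of smooth vectors
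\[
f=\chi\,a\,e^{i\lambda\varphi}+f_1
\]
with the following properties. The functions $a,\varphi$ are independent of $\lambda$, and are holomorphic and bounded on a complex ball centred at $x_0$. The cutoff $\chi$ is smooth, supported in the real part of this ball and equal to $1$ near $x_0$. The phase satisfies $\Im\varphi(x_0)=0$, $d\varphi(x_0)=-\xi_0$, and $\Im\varphi(y)\geq c|y-x_0|^2$ for real $y$. Finally $\|f_1\|_N$ is exponentially small.

The next lemma is standard. We include the proof because we need the uniformity.

\begin{lemma}\label{lem:packet}
If $f$ is a wave packet centred at $(x_0,\xi_0)\notin\MS_g$, then $\jap{T_g,f}$ is exponentially small. This is uniform for families of wave packets with uniform constants, whose centres stay in a compact set disjoint from $\MS_g$.
\end{lemma}

\begin{proof}
We may discard $f_1$ by \eqref{eq:T}. Choose $\delta>0$ such that $W_g$ is uniformly exponentially small for $|x-x_0|,|\xi-\xi_0|\leq\delta$. By \eqref{eq:inversion}, it suffices to show that for all other $(x,\xi)$ and every $N'$,
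\[
(f,\phi_{x,\xi})_{L^2}=\int\chi\,a\,e^{i\lambda\Psi}\,dy=\mc O\big(e^{-c\lambda}(1+|x|+|\xi|)^{-N'}\big),\qquad\Psi:=\varphi+\xi\cdot y+\tfrac i2(y-x)^2 .
\]
Integrations by parts against $e^{i\lambda\xi\cdot y}$ give the decay in $\xi$ at the cost of powers of $\lambda(1+|x|)$, and they preserve the form of the integral. So we only need a contour on which $\Im\Psi\geq c(1+|x|^2)$.

If $|x-x_0|\geq\delta$, the real contour will do. If $|\xi-\xi_0|\geq\delta$, take a cutoff $0\leq\rho\leq1$, equal to $1$ near $x_0$ and supported in a ball $|y-x_0|\leq\delta'$ where $\chi=1$. On the contour $y+i\delta'\rho(y)\frac{\xi-\xi_0}{|\xi-\xi_0|}$, Taylor's formula gives
\[
\Im\Psi\geq c|y-x_0|^2+\tfrac12|y-x|^2+\delta'\rho(y)(\delta-C\delta'),
\]
and this is enough if $\delta'$ is small.
\end{proof}

In the other direction we use the fact that the microsupport does not depend on the FBI transform. This is due to Sj\"ostrand \cite[Proposition 6.2]{Sj}; see \cite{HS} for an exposition covering distributions that depend on $\lambda$.

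\begin{proposition}[Sj\"ostrand]\label{prop:sjostrand}
For $(x,\xi)$ near $(x_0,\xi_0)$, let $f_{x,\xi}$ be a wave packet centred at $(x,\xi)$, with uniform constants. Assume that the phase and the amplitude are analytic in $(y,x,\xi)$, and that $\varphi=0$ and $a\neq0$ at $y=x$. If $\jap{T_g,f_{x,\xi}}$ is uniformly exponentially small, then $(x_0,\xi_0)\notin\MS_g$.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:MS}]
Let $b\in G$ and $x\in\R^d$ with $bx\neq\infty$. Then $\pi(b)\phi_{x,\xi}$ is a wave packet with phase $\log|(b^{-1})'(y)|-\xi\cdot b^{-1}y+\frac i2(b^{-1}y-x)^2$, and its constants are locally uniform in $(b,x,\xi)$. Its centre is
\[
\kappa_b(x,\xi):=\Big(y,\ {}^t(db^{-1}(y))\,\xi-d\log|(b^{-1})'|(y)\Big),\qquad y=bx .
\]
By \eqref{eq:T} and Lemma \ref{lem:packet}, if $\kappa_b(x,\xi)\notin\MS_g$ then $W_{gb'}(x',\xi')$ is uniformly exponentially small for $(b',x',\xi')$ near $(b,x,\xi)$. For $b={\rm Id}$ this is (1), and (1) shows that $K$ is closed. Since $\kappa_{b^{-1}}=\kappa_b^{-1}$ by the chain rule, we also get
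\[
(x,\xi)\in\MS_{gb}\iff\kappa_b(x,\xi)\in\MS_g .
\]
If $b$ is a dilation or a rotation, then $\kappa_b$ fixes $(0,0)$. Moreover $|(\bar n_\xi^{-1})'(y)|=(1+\xi\cdot y+|\xi|^2|y|^2/4)^{-1}$, so that $\kappa_{n_x\bar n_\xi}(0,0)=(x,\xi)$. This proves (2).

If $K$ were empty, then by (1) and compactness $W_g(0,0)$ would be exponentially small uniformly in $g$. But $g\mapsto W_g(0,0)$ is the function $\iota\phi_{0,0}$, whose norm in $L^2(\GG)$ is $\|\phi_{0,0}\|_{L^2}=(\pi/\lambda)^{d/4}$. This proves (3).

For (4), pick a point $\tau v_g$ of the open set with $0<\tau<\pi/2$. By \eqref{eq:poisson} and \eqref{eq:T}, $\jap{T_g,\pi(n_x\bar n_\xi)p_\tau}$ is uniformly exponentially small for $(x,\xi)$ near $(0,0)$. The function $p_\tau$ is a wave packet centred at $(0,0)$. Indeed its phase is $-\log(1+e^{-2i\tau}|y|^2)$, whose imaginary part is $\sin(2\tau)|y|^2+\mc O(|y|^4)$ near $0$, increases with $|y|$, and tends to $2\tau$ at infinity. The family $\pi(n_x\bar n_\xi)p_\tau$ thus satisfies the assumptions of Proposition \ref{prop:sjostrand}, and $g\notin K$.
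\end{proof}

\section{Application to real eigenfunctions and their nodal sets}\label{app:real}

Let $\Phi_k=\lambda_k^{-1}\log|u_k^\C|$, and let $dL$ be the Liouville measure on the unit tangent bundle $SM$, of total mass $|SM|=|\mathbb S^d|\,{\rm Vol}(M)$. We first restrict Theorem \ref{Th1} to each sphere bundle, including the zero section.

\begin{lemma}\label{lem:slices}
Locally uniformly in $\tau\in(-\pi/2,\pi/2)$, one has $\int_{SM}\big|\Phi_k(\tau v)-|\tau|\big|\,dL(v)\to0$.
\end{lemma}

\begin{proof}
Let $\gamma_v$ be the geodesic with initial velocity $v$. The integral $\int_{SM}\Phi_k(\tau\dot\gamma_v(t))\,dL(v)$ is subharmonic in $t+i\tau$, and it does not depend on $t$ by invariance of $dL$. It is therefore a convex function $m_k(\tau)$. By Theorem \ref{Th1}, $m_k\to|SM|\,|\tau|$ in $L^1_{\rm loc}$ away from $\tau=0$. By convexity, the convergence is locally uniform on the whole interval. We conclude with the upper bound $\Phi_k(\tau v)\leq|\tau|+o(1)$ given by \eqref{eq:upper}.
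\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:real}]
(1) At $\tau=0$, Lemma \ref{lem:slices} says that $\lambda_k^{-1}\log|u_k|\to0$ in $L^1(M)$. It remains to apply Jensen's inequality on $E$.

(2) Suppose that, along a subsequence, $u_k$ vanishes to order at least $\eps\lambda_k$ at points $x_k\to x$. In a holomorphic chart around $x$, the Schwarz lemma and \eqref{eq:upper} give $\Phi_k(z)\leq C+\eps\log|z-x_k|$. The limit of $\Phi_k$ would then be unbounded near $x$, which contradicts Theorem \ref{Th1}.

(3) Take non-negative functions $\alpha\in C_c^\infty(\R)$ and $\beta\in C_c^\infty(-\frac\pi2,\frac\pi2)$ with $\int\alpha=1$ and $\beta(0)=1$. Set $\Theta_v(t,\tau):=\alpha(t)\psi(\gamma_v(t))\beta(\tau)$. By Crofton's formula,
\[
2|\mathbb B^d|\int_{\{u_k=0\}}\psi\,d\mc H^d=\int_{SM}\ \sum_{t\,:\,u_k(\gamma_v(t))=0}\Theta_v(t,0)\,dL(v).
\]
For almost every $v$, the function $u_k\circ\gamma_v$ is not identically zero. The sum over its real zeros is then at most the sum over its complex zeros, which equals
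\[
\frac{\lambda_k}{2\pi}\iint\Phi_k(\tau\dot\gamma_v(t))\,(\pl_t^2+\pl_\tau^2)\Theta_v\,dt\,d\tau .
\]
Divide by $\lambda_k$ and integrate in $v$. By Lemma \ref{lem:slices}, we may replace $\Phi_k$ by $|\tau|$ in the limit. Since $\pl_\tau^2|\tau|=2\delta_0$, the limit is $\pi^{-1}|\mathbb S^d|\int_M\psi$.
\end{proof}

\end{document}
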